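\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[One Sylow subgroup determines a curve up to correspondences]{One Sylow subgroup determines a curve up to correspondences of degree prime to $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
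We study how much of a finitely generated field $K$ can be read from the isomorphism type of a Sylow $\ell$-subgroup of its absolute Galois group, where $\ell$ is a prime other than the characteristic. If $K$ has positive transcendence degree, we show that this group determines the characteristic, the transcendence degree and the maximal prime-to-$\ell$ extension of the constant field. We deduce that it determines its own fixed field when $K$ has positive characteristic, or is the function field of a curve over a number field, or is the function field of a variety with a smooth rational point.
\end{abstract}


\maketitle

\parskip=8pt plus 2pt minus 2pt

\section{Introduction}

A basic problem about the absolute Galois group $G_K$ of a field $K$ is to decide which parts of the group suffice to identify the field. Fix a prime $\ell$. We write $S_\ell(K)$ for a Sylow $\ell$-subgroup of $G_K$, and $K^{(\ell)}$ for its fixed field in an algebraic closure $\bar K$. Both are well defined up to isomorphism. By a \emph{function field} we mean a finitely generated field of positive transcendence degree over its prime field. Its \emph{constant field} is the algebraic closure of the prime field inside it.

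The full group $G_K$ determines $K$ when $K$ is a global field, by the theorems of Neukirch and Uchida \cite{Ne,U1,U2}. Pop extended this, up to inseparability, to all infinite finitely generated fields \cite{Po1,Po2}. Pop also asked whether the Sylow subgroups of $G_K$ already determine a number field $K$. Lubotzky and Neftin \cite{LN} showed that they do not, by exhibiting non-isomorphic number fields which are \emph{Sylow-conjugate}, meaning that $K_1^{(\ell)} \simeq K_2^{(\ell)}$ for every $\ell$. In their examples the groups are isomorphic because their fixed fields are. This leaves the anabelian part of the question: is that the only way for two Sylow subgroups to be isomorphic?

The known results all describe information which Sylow subgroups, or their invariants, fail to see:
\begin{itemize}
\item for an $\ell$-adic field, Labute \cite{La} answered a question of Serre by presenting $S_\ell(K)$ as a Demu\v{s}kin group of countable rank, and for odd $\ell$ the presentation depends only on the roots of unity in $K(\mu_\ell)$;
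\item for a variety over an algebraically closed field, the Sylow subgroups of its field of functions depend only on the dimension and the ground field \cite[Prop.~20 and Rem.~21]{BT}; and
\item for a global field and odd $\ell$ different from the characteristic, Bary-Soroker, Jarden and Neftin \cite{BJN} wrote $S_\ell(K)$ as a semidirect product of a free pro-$\ell$ group and $\Z_\ell$. They found the indecomposable summands of the Frattini quotient of the free factor, and the list is the same for all number fields.
\end{itemize}
Recent extensions of the Neukirch--Uchida theorem do not reach Sylow subgroups. Those in \cite{KS,Sh} concern quotients of $G_K$, and the one in \cite{MST} concerns subgroups which contain a non-trivial normal subgroup of $G_\Q$.

Our aim is to answer the question for all function fields of positive characteristic and for all curves over number fields. The main result is the following.

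\begin{theorem}\label{th:main}
Let $K_1$ be a function field and $K_2$ an infinite finitely generated field, neither of characteristic $\ell$. Suppose that one of the following holds:
\begin{enumerate}
\item $K_1$ has positive characteristic;
\item $K_1$ has transcendence degree one;
\item some model of $K_1$ over its constant field has a smooth closed point of degree prime to $\ell$.
\end{enumerate}
Then $S_\ell(K_1) \simeq S_\ell(K_2)$ if and only if $K_1^{(\ell)} \simeq K_2^{(\ell)}$.
\end{theorem}

The theorem rests on a rigidity statement for constant fields, which needs none of the three hypotheses.

\begin{theorem}\label{th:constants}
Let $K_1$ be a function field and $K_2$ an infinite finitely generated field, neither of characteristic $\ell$, with constant fields $k_1$ and $k_2$. Let $\alpha: S_\ell(K_1) \to S_\ell(K_2)$ be an isomorphism. Then $K_1$ and $K_2$ have the same characteristic and the same transcendence degree, and there is a field isomorphism $\gamma: \bar k_1 \to \bar k_2$ with
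$$\alpha(s)|_{\bar k_2} = \gamma \circ s|_{\bar k_1} \circ \gamma^{-1} \quad \mbox{ for all } s \in S_\ell(K_1).$$
In particular $k_1^{(\ell)} \simeq k_2^{(\ell)}$. In characteristic $0$ the isomorphism $\gamma$ is unique.
\end{theorem}

\begin{corollary}\label{cor:classification}
\hspace{0pt}
\begin{enumerate}
\item Let $K_i$ be a function field of transcendence degree $d_i$ whose constant field has $p_i^{f_i}$ elements, where $p_i \neq \ell$ is prime. Then $S_\ell(K_1) \simeq S_\ell(K_2)$ if and only if $p_1=p_2$, $d_1=d_2$, and $f_1$ and $f_2$ have the same $\ell$-adic valuation.
\item For number fields $k_1$ and $k_2$, we have $S_\ell(k_1(t)) \simeq S_\ell(k_2(t))$ for all $\ell$ if and only if $k_1$ and $k_2$ are Sylow-conjugate.
\end{enumerate}
\end{corollary}

For instance, the local fields $\F_7((t))$ and $\F_{13}((t))$ have isomorphic Sylow $3$-subgroups, but $\F_7(t)$ and $\F_{13}(t)$ do not. One cannot ask in Theorem \ref{th:main} that every group isomorphism come from the fields; Proposition \ref{prop:exotic} shows that this fails for every curve. Two cases of the question are not settled here. We do not decide whether $S_\ell(K)$ determines $K^{(\ell)}$ when $K$ is itself a number field, and for function fields outside (1)--(3) we obtain only Theorem \ref{th:constants}.

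The difficulty is that $K^{(\ell)}/K$ is infinite, so a homomorphism from $S_\ell(K)$ to an infinite group need not come from any finite extension of $K$. Our approach is to work with the Galois module structure of the geometric part of $S_\ell(K)$, where a corestriction argument returns us to a finite level. The characters occurring in these modules have algebraic Frobenius eigenvalues, and the six exponentials theorem then identifies the Frobenius elements. Embedding problems with kernel $\F_\ell[G]^r$, for $r$ large, convert this into the isomorphism $\gamma$.

Several of these tools have been used for related purposes. Serre applied the six exponentials theorem to $\ell$-adic characters in \cite[Ch.~III]{Se2}. Tamagawa recovered Frobenius elements from weights in \cite{Ta}, and Shimizu \cite{Sh}, following Takahashi, recovers residue characteristics from $\ell$-adic logarithms. The use of free modules over a group ring to pass from conjugacy of elements to conjugacy of groups goes back to Uchida \cite{U1}; see also \cite{JR,KS}, and \cite[Th.~B]{MST} for a related statement.

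Section \ref{sec:known} fixes notation and lists the results we quote. In section \ref{sec:geometric} we describe the characters just mentioned and use them to locate the geometric subgroup. Section \ref{sec:frobenius} proves Theorem \ref{th:constants}, and in section \ref{sec:correspondences} we build the correspondences which give Theorem \ref{th:main}.

\section{Notation and Known Results}\label{sec:known}

All fields have characteristic different from $\ell$. Subgroups of profinite groups are closed and homomorphisms are continuous. We put $G_K=\Aut(\bar K/K)$, and $\chi$ denotes the $\ell$-adic cyclotomic character. We write $T_\ell(A)$ for a Tate module and $V_\ell(A) = T_\ell(A)\otimes \bar\Q_\ell$.

Let $S$ be a Sylow $\ell$-subgroup of a profinite group $G$. Then $S$ meets each normal subgroup in a Sylow subgroup, and maps onto a Sylow subgroup of each quotient. We will often use two consequences.
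\begin{itemize}
\item[(S1)] Each open $U \subseteq S$ is a Sylow subgroup of an open subgroup of $G$. (Take $UH$, where $H$ is open and normal in $G$ and $H \cap S \subseteq U$.)
\item[(S2)] If $H \subseteq G$ is open and $\rho$ maps $H$ to a compact $\ell$-adic Lie group, then $\rho(S \cap H)$ is open in $\rho(H)$. (Shrink $H$ until it is normal in $G$ and $\rho(H)$ is pro-$\ell$.)
\end{itemize}

Now let $K$ be an infinite finitely generated field with constant field $k$ and transcendence degree $d \geq 0$. Let $\pi: G_K \to G_k$ be restriction, and set
$$S = S_\ell(K), \qquad N = S \cap G_{K\bar k}, \qquad P = \pi(S).$$
Then $N$ and $P$ are Sylow subgroups of $G_{K \bar k}$ and $G_k$. We call $N$ the \emph{geometric subgroup}. It has cohomological dimension $d$ by \cite[I.3.3 and II.4.2]{Se3}. If $k$ is finite then $P \simeq \Z_\ell$. If $k$ is a number field then no open subgroup of $P$ is finitely generated, by (S1). When two fields $K_1$ and $K_2$ are in play, we attach subscripts to all of this notation.

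Our information on Frobenius eigenvalues comes from Weil's theorem and Grothendieck's semistable reduction theorem \cite[Exp.~IX]{Gr}.

\begin{theorem}\label{th:weights}
Let $A$ be an abelian variety over a finite extension of $\F_p$ or $\Q_p$, where $p \neq \ell$. After a finite extension of the ground field, the Galois action on the semisimplification of $V_\ell(A)$ factors through the absolute Galois group of the residue field $\F_{p^m}$. Each eigenvalue of Frobenius is algebraic, and all of its complex conjugates have absolute value $p^{mw/2}$ for a single $w \in \{0,1,2\}$. If the ground field is finite or $A$ has good reduction, then $w=1$.
\end{theorem}

Here a finite field is regarded as its own residue field. Combining the last sentence of the theorem with (S2) gives

\begin{corollary}\label{cor:weights}
Let $A$ be an abelian variety over a finite extension $k'$ of $k$. As a representation of any open subgroup of $P \cap G_{k'}$, the space $V_\ell(A)$ has neither the trivial character nor $\chi$ as a subquotient.
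\end{corollary}

Let $\cL \subseteq \bar\Q_\ell$ be the set of logarithms of those $\ell$-adic units which are algebraic over $\Q$. It is a $\Q$-vector space, and a unit has logarithm $0$ only if it is a root of unity. We use the $\ell$-adic six exponentials theorem \cite{Se1} in the following form.

\begin{theorem}\label{th:six}
Let $\lambda_0,\lambda_1,\lambda_2 \in \cL$ be linearly independent over $\Q$. If $r \in \Q_\ell$ satisfies $r\lambda_j \in \cL$ for each $j$, then $r \in \Q$.
\end{theorem}

Finally, valuations will be supplied by a theorem of Engler and Koenigsmann \cite{EK} for odd $\ell$, and of Engler and Nogueira \cite{EN} for $\ell=2$; see \cite[Th.~5.4.3]{EP}.

\begin{theorem}\label{th:valuation}
Let $\Omega$ be a field such that $G_\Omega$ is a pro-$\ell$ group which is neither procyclic nor isomorphic to $\Z_2 \rtimes \Z/2\Z$. If $G_\Omega$ has a non-trivial abelian normal subgroup, then $\Omega$ has a non-trivial henselian valuation of residue characteristic different from $\ell$.
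\end{theorem}

\section{Locating the geometric subgroup}\label{sec:geometric}

We begin by showing that an equivariant homomorphism on $N$ can be approximated by one which is defined at a finite level. The group $S$ acts on $N$ by conjugation, and on $P$-modules through $\pi$.

\begin{lemma}\label{le:descent}
Let $T$ be a free $\Z_\ell$-module of finite rank with an action of $P$, let $\theta: N \to T$ be an $S$-equivariant homomorphism, and let $n \geq 1$. Then there are a finite extension $K'/K$ inside $K^{(\ell)}$ and an $S$-equivariant homomorphism $\theta': G_{K'\bar k} \to T$ with $\theta'|_N \equiv \theta \bmod \ell^n$.
\end{lemma}

\begin{proof}
Let $H$ run over the groups $G_{K'\bar k}$. They are normalized by $S$, their indices in one another are prime to $\ell$, and their intersection is $N$. Hence
$$\Hom(N,T/\ell^m) = \varinjlim_H \Hom(H,T/\ell^m) \quad \mbox{ for every } m.$$
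Choose $H_0$ so that $\theta \bmod \ell^n$ extends to $H_0$. For $H \subseteq H_0$, consider
$$[H_0:H]^{-1} \mathrm{cor}: \Hom(H,T/\ell^m) \to \Hom(H_0,T/\ell^m).$$
Since $\mathrm{cor} \circ \mathrm{res}$ is multiplication by the index, these maps are compatible with restriction. They therefore define a map $r_m: \Hom(N,T/\ell^m) \to \Hom(H_0,T/\ell^m)$ which is a left inverse to restriction. The maps $r_m$ commute with the action of $S$ and with reduction of coefficients. Thus $\theta' = \varprojlim r_m(\theta \bmod \ell^m)$ is $S$-equivariant, and modulo $\ell^n$ it is the chosen extension of $\theta$.
\end{proof}

In what follows, $\cO$ denotes the ring of integers in some finite extension of $\Q_\ell$ inside $\bar\Q_\ell$.

\begin{definition*}
An \emph{eigencharacter} of $K$ is a character $\kappa: \pi(U) \to \cO^\times$, with $U$ open in $S$, for which there is a non-zero homomorphism $\theta: U \cap N \to \cO$ satisfying
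$$\theta(sxs^{-1}) = \kappa(\pi(s))\, \theta(x) \quad \mbox{ for all } s \in U,\ x \in U \cap N.$$
\end{definition*}

\begin{proposition}\label{prop:eigencharacters}
Let $K$ be a function field.
\begin{enumerate}
\item Every eigencharacter agrees on an open subgroup of $P$ either with $\chi$, or with a one-dimensional quotient of $V_\ell(A)$ for some abelian variety $A$ over a finite extension of $k$.
\item Let $A$ be $\mathbb{G}_m$ or an elliptic curve over a finite extension $k'$ of $k$, and let $\kappa$ be a character of $G_{k'}$ which is a quotient of $V_\ell(A)$. Then the restriction of $\kappa$ to some open subgroup of $P$ is an eigencharacter.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), use (S1) to replace $K$ by a finite extension for which $U=S$. Lemma \ref{le:descent}, with $n$ large, gives a non-zero homomorphism $\theta': G_{K' \bar k} \to \cO$ which transforms under $S$ by $\kappa$. By de Jong's theorem \cite{dJ}, some finite extension $K''$ of $K'$ is the function field of a smooth projective variety $X$ over the constant field of $K''$. Since $\cO$ is torsion-free, $\theta'$ remains non-zero on $G_{K''\bar k}$. This restriction is equivariant for the open subgroup $S'' = S \cap G_{K''}$ of $S$.

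On an inertia group at a prime divisor of $X_{\bar k}$, the map $\theta'$ induces a homomorphism $\Z_\ell(1) \to \cO$ which is equivariant for the stabilizer of the divisor in $S''$. This stabilizer is open. So if one of these homomorphisms is non-zero, then $\kappa = \chi$ on an open subgroup of $P$. If they all vanish, then $\theta'$ factors through $\pi_1(X_{\bar k})$ by purity. It then factors through $T_\ell(A)$, where $A$ is the Albanese variety of $X$, and $\kappa|_{\pi(S'')}$ is a quotient of $V_\ell(A)$.

For (2), we use $d \geq 1$ to embed $k'(A)$ in $\bar K$ over $k'$. The compositum $K' = Kk'(A)$ is finite over $K$. The map
$$G_{K'\bar k} \to \pi_1(A_{\bar k}) \to T_\ell(A)$$
is $G_{K'}$-equivariant, and its image is open because $K'\bar k$ is finitely generated over $\bar k(A)$. Put $U = S \cap G_{K'}$. By (S2), the image of $U \cap N$ is still open. Composing with a non-zero map $T_\ell(A) \to \cO$ which transforms by $\kappa$ gives the required $\theta$.
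\end{proof}

We can now describe $N$ in terms of the group $S$ alone. The first half of the proof is a version of the finiteness theorem of Katz and Lang \cite{KL}.

\begin{proposition}\label{prop:geometric}
Let $K$ be an infinite finitely generated field. Then $N$ is the largest normal subgroup $R$ of $S$ with the following property: for every open $U \subseteq S$, every homomorphism $U \to \Z_\ell$ vanishes on $U \cap R$.
\end{proposition}

\begin{proof}
If $N$ did not have the property, then $d \geq 1$ and a trivial character would be an eigencharacter. This is excluded by Proposition \ref{prop:eigencharacters} and Corollary \ref{cor:weights}.

Now let $R$ be any normal subgroup with the property. Taking $U$ to be the preimage of an open subgroup $P' \subseteq P$, we see that every homomorphism $P' \to \Z_\ell$ vanishes on $P' \cap \pi(R)$. We must show that $\pi(R)$ is trivial. This is clear if $k$ is finite, since then $P \simeq \Z_\ell$.

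Suppose that $k$ is a number field and that $1 \neq g \in \pi(R)$. Choose a totally imaginary finite Galois extension $M/k$ on which $g$ acts non-trivially. By class field theory, $\Hom(G_M,\Q_\ell)$ has dimension at least $[M:\Q]/2+1$. Its $g$-invariant part is $\Hom(G_{M^g},\Q_\ell)$, which has dimension at most $[M^g:\Q] \leq [M:\Q]/2$. So for some $\psi: G_M \to \Z_\ell$ the homomorphism $x \mapsto \psi(gxg^{-1}x^{-1})$ is non-zero. It is then non-zero on the Sylow subgroup $P' = P \cap G_M$. But $gxg^{-1}x^{-1} \in P' \cap \pi(R)$ for all $x \in P'$, a contradiction.
\end{proof}

\section{Recognizing Frobenius elements}\label{sec:frobenius}

Let $\alpha: S_1 \to S_2$ be as in Theorem \ref{th:constants}. Proposition \ref{prop:geometric} gives $\alpha(N_1) = N_2$. Comparing cohomological dimensions, we get $d_1 = d_2$, so $K_2$ is a function field as well. Moreover $\alpha$ induces an isomorphism
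$$\alpha_0: P_1 \to P_2,$$
and if $\kappa$ is an eigencharacter of $K_2$, then $\kappa \circ \alpha_0$ is an eigencharacter of $K_1$. Since $P_1 \simeq P_2$, the constant fields are both finite or both number fields. In the second case we identify each $\bar k_i$ with $\bar \Q$.

For a prime $p \neq \ell$, identify $G_{\F_p}$ with $\hat \Z$ by means of the Frobenius automorphism, and regard $\Z_\ell$ as a subgroup of $\hat\Z$. Let $0 \neq u \in \Z_\ell$. We say that $g \in P$ has \emph{type} $(p,u)$ in either of two situations:
\begin{itemize}
\item $k$ has characteristic $p$ and $g=u$; or
\item $k$ is a number field, $g$ fixes a place of $\bar \Q$ above $p$, and $g$ acts on its residue field as $u$.
\end{itemize}
For an eigencharacter $\kappa$ and any $g \in P$ we put $\log \kappa(g) = \frac{1}{n} \log \kappa(g^n)$, where $n \geq 1$ is chosen so that $\kappa(g^n)$ is defined.

\begin{lemma}\label{le:logs}
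Let $K$ be a function field, and let $g \in P$ have type $(p,u)$.
\begin{enumerate}
\item For each eigencharacter $\kappa$ we have $\log \kappa(g) = u \log \beta$, where $\beta$ is an algebraic $\ell$-adic unit whose complex conjugates all have absolute value $p^{w/2}$ for some $w \in \{0,1,2\}$. For $\kappa = \chi$ one can take $\beta = p$.
\item There are eigencharacters $\kappa_0,\kappa_1,\kappa_2$, with $\kappa_0$ a restriction of $\chi$, such that the numbers $\log \kappa_j(g)$ are linearly independent over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertion about $\chi$ is clear. So for (1) we may assume, by Proposition \ref{prop:eigencharacters}, that $\kappa$ is a quotient of some $V_\ell(A)$. Apply Theorem \ref{th:weights}, after completing at the place fixed by $g$ if $k$ is a number field. Take the ground field large enough that its Galois group acts through a pro-$\ell$ group. For a suitable $n$, the element $g^n$ acts on the semisimplification of $V_\ell(A)$ as the $(nu/m)$th power of the Frobenius of $\F_{p^m}$. Hence $\log \kappa(g) = \frac{u}{m} \log b$ for an eigenvalue $b$ of this Frobenius, and we take $\beta$ to be an $m$th root of $b$.

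For (2), choose distinct imaginary quadratic fields $L_1$ and $L_2$ in which $p$ splits. Take elliptic curves over $\bar\Q$ with complex multiplication by $L_1$ and $L_2$; if $k$ is finite, take their reductions at a place above $p$ instead. Over a finite extension of $k$, the space $V_\ell$ of the $j$th curve is a sum of two characters. By Proposition \ref{prop:eigencharacters}, either of these restricts to an eigencharacter $\kappa_j$, and $\chi$ restricts to an eigencharacter $\kappa_0$.

Since $p$ splits in $L_j$, the curves have potentially good ordinary reduction above $p$, by Deuring's criterion. So the eigenvalue $b_j$ attached to $\kappa_j$ lies in $L_j$, and no non-zero power of it is rational. As $L_1 \cap L_2 = \Q$, the numbers $p, b_1, b_2$ are multiplicatively independent. Their logarithms are therefore linearly independent over $\Q$.
\end{proof}

\begin{lemma}\label{le:types}
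If $g \in P_1$ has type $(p_1,u_1)$ and $\alpha_0(g)$ has type $(p_2,u_2)$, then $p_1=p_2$ and $u_1=u_2$.
\end{lemma}

\begin{proof}
Choose eigencharacters $\kappa_j$ of $K_2$ as in Lemma \ref{le:logs}(2) for the element $\alpha_0(g)$. Then $\log \kappa_j(\alpha_0(g)) = u_2\lambda_j$, where the $\lambda_j \in \cL$ are linearly independent and $\lambda_0 = \log p_2$. Each $\kappa_j \circ \alpha_0$ is an eigencharacter of $K_1$, so Lemma \ref{le:logs}(1) gives $u_2 \lambda_j \in u_1 \cL$. By Theorem \ref{th:six}, the ratio $r = u_2/u_1$ is rational.

For $j=0$ we have $r \log p_2 = \log \beta$, where the conjugates of $\beta$ have absolute value $p_1^{w/2}$. Writing $r=a/b$, we see that $p_2^a/\beta^b$ is a root of unity. Hence $p_2^r = p_1^{w/2}$ as real numbers. Since $r \neq 0$, this forces $p_1=p_2$ and $r \in \{\frac12, 1\}$. The same argument for $\alpha^{-1}$ gives $r^{-1} \in \{\frac12,1\}$, and so $r=1$.
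\end{proof}

This lemma is all we need when the constant fields are finite. For number fields we must first find elements to which it applies.

\begin{lemma}\label{le:conjugate}
Suppose that $k_1$ and $k_2$ are number fields. Then $s$ and $\alpha_0(s)$ are conjugate in $G_\Q$ for every $s \in P_1$.
\end{lemma}

\begin{proof}
Let $M/\Q$ be a finite Galois extension containing $k_1$. By compactness, it is enough to show that $s$ and $\alpha_0(s)$ are conjugate in $\Gal(M/\Q)$. Choose a finite Galois extension $M'/\Q$ containing $M$ with $\alpha_0(P_1 \cap G_{M'}) \subseteq G_M$. By the Chebotarev density theorem there is a place $v$ of $\bar\Q$, above a prime $p \neq \ell$ which is unramified in $M'$, whose Frobenius on $M'$ is $s|_{M'}$.

A Sylow subgroup of the decomposition group of $v$ has the form $D = \langle \tau \rangle \rtimes \langle g \rangle$. Here both factors are isomorphic to $\Z_\ell$, the element $g$ acts on the residue field as $1 \in \Z_\ell$, and $g\tau g^{-1} = \tau^{\chi(g)}$ with $\chi(g)$ of infinite order. Since $s|_{M'}$ has $\ell$-power order, $g|_{M'} = s|_{M'}$. The group $D$ lies in $H = \langle s \rangle G_{M'}$, and $P_1 \cap H$ is a Sylow subgroup of $H$. After moving $v$ by an element of $H$, we may therefore assume that $D \subseteq P_1$. We still have $g|_{M'} = s|_{M'}$, because $H/G_{M'}$ is abelian. Now $g \in P_1$ has type $(p,1)$.

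Apply Theorem \ref{th:valuation} to the fixed field of $\alpha_0(D)$. It shows that $\alpha_0(D)$ fixes a place above some prime $p' \neq \ell$. The intersection of $\alpha_0(D)$ with the inertia group of this place is abelian, because $p' \neq \ell$. It contains the commutator $\alpha_0(\tau)^{\chi(g)-1}$, which does not commute with $\alpha_0(g)$. Hence $\alpha_0(g)$ is not in the inertia group, and it has type $(p',u')$ for some $u' \neq 0$. By Lemma \ref{le:types} this type is $(p,1)$.

So $g$ and $\alpha_0(g)$ both act on $M$ as the $\ell$-part of a Frobenius element at $p$, and they are conjugate in $\Gal(M/\Q)$. By the choice of $M'$, they agree on $M$ with $s$ and $\alpha_0(s)$ respectively.
\end{proof}

The next result makes the conjugating element independent of $s$. In Uchida's argument the coefficient prime can be chosen large. Here it must be $\ell$, and we compensate by taking a free module of large rank.

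\begin{proposition}\label{prop:uchida}
Let $k$ be a number field and $P$ a Sylow $\ell$-subgroup of $G_k$. Let $\phi: P \to G_\Q$ be a homomorphism such that $\phi(s)$ is conjugate to $s$ for every $s \in P$. Then there is a unique $\gamma \in G_\Q$ with $\phi(s) = \gamma s \gamma^{-1}$ for all $s \in P$.
\end{proposition}

\begin{proof}
Let $M/\Q$ be a finite Galois extension containing $k$, with group $G$ of order $n$. Choose $r$ with $\ell^r > n^n$, and put $V = \F_\ell[G]^r$. Split embedding problems with abelian kernel have proper solutions over $\Q$ \cite[Prop.~16.4.5]{FJ}. So there is a Galois extension $\tilde M/\Q$ containing $M$ for which restriction to $M$ is the projection $V \rtimes G \to G$.

The Sylow subgroup $P \cap G_M$ of $G_M$ maps onto $V$. The hypothesis shows that $\phi$ carries $P \cap G_M$ into $G_M$ and $P \cap G_{\tilde M}$ into $G_{\tilde M}$. Thus $\phi$ induces a linear map $f: V \to V$ satisfying
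$$f(x) \in Gx \quad \mbox{ and } \quad f(sx) = \phi(s) f(x) \qquad (x \in V,\ s \in P).$$
The first condition says that $V$ is the union of the $n$ subspaces $V_c = \{x : f(x) = cx\}$, where $c \in G$. Fix $c$ so that $V_c$ has index at most $n$. Then $W = \bigcap_{h \in G} hV_c$ is a submodule of index at most $n^n$. The fixed space of a non-trivial element of $G$ has index at least $\ell^r$ in $V$, so $G$ acts faithfully on $W$. For $x \in W$ and $s \in P$ we have
$$c s x = f(sx) = \phi(s) f(x) = \phi(s) c x.$$
Therefore $\phi(s) = csc^{-1}$ on $M$ for all $s \in P$.

The elements of $G_\Q$ with this property on $M$ form a non-empty closed set which shrinks as $M$ grows. Any $\gamma$ in the intersection of these sets induces $\phi$. For uniqueness, note that an element which centralizes $P$ acts trivially on each $V$, and hence on each $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:constants}]
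We saw above that $d_1=d_2$, and that the constant fields are both finite or both number fields. If they are number fields, apply Lemma \ref{le:conjugate} and Proposition \ref{prop:uchida} to $\alpha_0$. If they are finite, then every non-trivial element of $P_i$ has a type. Lemma \ref{le:types} shows that the characteristics agree, that $P_1=P_2$ inside $\Z_\ell$, and that $\alpha_0$ is the identity. Any isomorphism $\gamma: \bar k_1 \to \bar k_2$ will then do.
\end{proof}

\section{Finding correspondences of degree prime to $\ell$}\label{sec:correspondences}

For a function field $K$, write $F = K^{(\ell)}$ and $E = F \cap \bar k$. Then $E = k^{(\ell)}$ is an infinite perfect field with $G_E=P$. The field $KE$ is the function field of a geometrically integral variety $X$ over $E$, and $S$ is a Sylow subgroup of $G_{E(X)}$.

One might hope to prove Theorem \ref{th:main} by extending $\gamma$ to a field isomorphism which induces $\alpha$. We first show that this is not always possible.

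\begin{proposition}\label{prop:exotic}
If $K$ is a function field of transcendence degree one, then $S$ has automorphisms which are not induced by any automorphism of the field $\bar K$.
\end{proposition}

\begin{proof}
The group $\Aut(S)$ is a Polish group. A basis at the identity is given by the subgroups which preserve an open normal subgroup $U$ and act trivially on $S/U$. The normalizer of $S$ in $G_K$ has compact image $\mathcal{C}$ in $\Aut(S)$. Since $K$ has only countably many embeddings in $\bar K$, the automorphisms induced from $\bar K$ lie in countably many cosets of $\mathcal{C}$. By Baire's theorem it suffices to show that $\mathcal{C}$ is not open.

Fix $U$, and a transcendental $t \in K$. The map $S \to S/U$ extends to $G_{E(C)}$ for some smooth projective curve $C$ with $KE \subseteq E(C) \subseteq F$. This defines an $S/U$-torsor over an open subset $C^\circ$ of $C$. The scheme of isomorphisms between its two pullbacks to $C^\circ \times C^\circ$ is a finite \'etale cover, and it contains a copy $\Delta$ of the diagonal. Let $Y \to C \times C$ be a smooth projective model of the component containing $\Delta$. It is geometrically connected because $\Delta$ is.

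Take a sufficiently ample divisor $H$ on $Y$ and a general member $Z$ of $|\bar\Delta + \ell H|$. By Bertini's theorem $Z$ is smooth and geometrically connected. The two projections $f_1, f_2: Z \to C$ have degree $1$ modulo $\ell$. So each $f_i^*$ extends to an isomorphism $\iota_i: \bar K \to \overline{E(Z)}$ carrying $S$ to one fixed Sylow subgroup of $G_{E(Z)}$. Then $\sigma = \iota_2^{-1}\iota_1$ normalizes $S$. The two pullbacks of the torsor to $E(Z)$ are isomorphic, so after adjusting $\iota_1$ by an element of $S$, the automorphism $\sigma$ acts trivially on $S/U$.

Every element of $\mathcal{C}$ multiplies the Kummer character $N \to \Z_\ell(1)$ of $t$ by a unit. If $\sigma$ did so, then $f_1^*t$ and $f_2^*t$ would have proportional Kummer characters on a Sylow subgroup of $G_{\bar k(Z)}$, and hence on the whole group. Their divisors would then have the same support. But take a curve in $Y$ which dominates $\{c\} \times C$, where $c$ is a zero of $t$. A general $Z$ meets this curve at a point where $f_2^*t$ is a unit, and $f_1^*t$ vanishes there. Thus $\mathcal{C}$ contains no neighborhood of the identity.
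\end{proof}

We will instead construct a finite extension, of degree prime to $\ell$ over both fields, without requiring it to be compatible with $\alpha$. When $X$ has a rational point, this can be done by the projection argument of \cite[Prop.~20]{BT}.

\begin{lemma}\label{le:projection}
If $X$ has a smooth $E$-point, then $F \simeq E(t_1,\ldots,t_d)^{(\ell)}$.
\end{lemma}

\begin{proof}
We may take $X$ projective. Blow up the point, and let $H$ be the pullback of a hyperplane section and $B$ the exceptional divisor. Both $H$ and $H-B$ are generated by global sections, and $(H-B)^d = H^d-1$. So one of them has top self-intersection $m$ prime to $\ell$. Since $E$ is infinite, $d+1$ general sections of that one have no common zero. They define a morphism to $\mathbb{P}^d$ of degree $m$. Hence $S$ is also a Sylow subgroup of $G_{E(t_1,\ldots,t_d)}$.
\end{proof}

For the next three results, let $\alpha: S_1 \to S_2$ be as in Theorem \ref{th:constants}, in characteristic $0$. We use $\gamma$ to identify $\bar k_1$ with $\bar k_2$, and call this field $\bar k$. Then $P_1=P_2=P$, $E_1=E_2=E$ and $\pi_2 \circ \alpha = \pi_1$. We choose the varieties $X_i$ smooth and projective. Given a finite extension $E'/E$, we write
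$$P' = G_{E'}, \qquad F_i' = F_iE', \qquad U_i = G_{F_i'}.$$
Then $U_i$ is a Sylow subgroup of $G_{E'(X_i)}$, it is an extension of $P'$ by $N_i$, and $\alpha(U_1)=U_2$.

\begin{lemma}\label{le:points}
Suppose that $X_1(E') \neq \emptyset$. Then there are a section $\sigma: P' \to U_1$ of $\pi_1$, and valuations $v_i$ on $\bar K_i$ which are trivial on $\bar k$ and have residue field $\bar k$, such that $\sigma(P')$ fixes $v_1$ and $\alpha\sigma(P')$ fixes $v_2$. In particular $v_i$ has residue field $E'$ on $F_i'$, and $X_2(E') \neq \emptyset$.
\end{lemma}

\begin{proof}
A regular system of parameters at an $E'$-point gives a valuation on $E'(X_1)$ with value group $\Z^d$ and residue field $E'$. Its decomposition group has a Sylow subgroup $D \simeq \Z_\ell(1)^d \rtimes P'$. Choose the extension $v_1$ to $\bar K_1$ so that $D \subseteq U_1$, and let $\sigma$ be a section with image in $D$.

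We note that $E'$ has no non-trivial henselian valuation. Indeed, by (S1) the $\ell$-torsion of $\Br(E')$ contains that of a number field, and so is infinite. For a henselian algebraic extension of $\Q$ this torsion has order at most $\ell$.

Let $\Omega$ be the fixed field of $\alpha(D)$. Among the henselian valuations on $\Omega$ which are trivial on $E'$, including the trivial one, choose $w$ whose residue field $\Omega_w$ has least transcendence degree. Its inertia group $I$ lies in $\alpha(D) \cap N_2 \simeq \Z_\ell^d$. So $G_{\Omega_w} = \alpha(D)/I$ maps onto $P'$ with abelian kernel, and $E'$ is algebraically closed in $\Omega_w$.

If this kernel were non-trivial, Theorem \ref{th:valuation} would give a non-trivial henselian valuation on $\Omega_w$. Its restriction to $E'$ would be henselian, and hence trivial. Composing it with $w$ would contradict minimality. Therefore $I \simeq \Z_\ell^d$, and the value group of $w$ has rational rank at least $d$. By Abhyankar's inequality, $\Omega_w$ is algebraic over $E'$. We take $v_2$ to be the extension of $w$ to $\bar K_2$.

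Residues of elements of $F_i'$ are fixed by $P'$, so they lie in $E'$. Since $X_2$ is proper, the center of $v_2$ gives an $E'$-point of $X_2$.
\end{proof}

For a semi-abelian variety $A$ over $E'$ and $n \geq 1$, let
$$\delta: A(F_i')/\ell^n \hookrightarrow H^1(U_i,A[\ell^n])$$
be the Kummer map. We call the elements of its image \emph{Kummer classes}.

\begin{proposition}\label{prop:kummer}
Suppose that $d=1$ and $X_1(E') \neq \emptyset$, and let $A$ be an abelian variety over $E'$. Then $\alpha^*: H^1(U_2,A[\ell^n]) \to H^1(U_1,A[\ell^n])$ carries Kummer classes to Kummer classes.
\end{proposition}

\begin{proof}
Take $\sigma$, $v_1$ and $v_2$ from Lemma \ref{le:points}, and let $x \in A(F_2')$. A compatible system of $\ell$-power division points of $x$ gives a cocycle $c: U_2 \to T_\ell(A)$. Its pullback $\theta = c \circ \alpha|_{N_1}$ is a $U_1$-equivariant homomorphism. By (S1) and Lemma \ref{le:descent}, there are a smooth projective curve $C$ with $E'(X_1) \subseteq E'(C) \subseteq F_1'$ and a $U_1$-equivariant homomorphism
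$$\theta': G_{\bar k(C)} \to T_\ell(A), \qquad \theta'|_{N_1} \equiv \theta \bmod \ell^n.$$
The valuation $v_1$ gives an $E'$-point of $C$, and so a morphism $j: C \to \Jac(C)$ over $E'$.

By Corollary \ref{cor:weights}, the map $\theta'$ kills all inertia groups. It therefore factors through a $P'$-equivariant map $T_\ell(\Jac(C)) \to T_\ell(A)$. By (S2) there is a number field $k' \subseteq E'$, over which both abelian varieties are defined, such that $G_{k'}$ and $P'$ have the same image on the product of their Tate modules. Faltings' theorem \cite{Fa} says that the $G_{k'}$-equivariant maps between these modules form the group $\Hom_{k'}(\Jac(C),A) \otimes \Z_\ell$. So our map agrees modulo $\ell^n$ with a homomorphism $h: \Jac(C) \to A$.

Regard $y = h \circ j$ as an element of $A(E'(C)) \subseteq A(F_1')$. By construction $\alpha^*\delta(x) - \delta(y)$ vanishes on $N_1$, so it is inflated from a class $e \in H^1(P',A[\ell^n])$. We compute $e$ by pulling back along $\sigma$. Since $A$ is proper, $v_i$ gives a reduction map $A(\bar K_i) \to A(\bar k)$. This map is the identity on $A(\bar k)$ and is equivariant for the stabilizer of $v_i$. Hence the reductions $\bar x$ and $\bar y$ lie in $A(E')$, and
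$$e = (\alpha\sigma)^*\delta(x) - \sigma^*\delta(y)$$
is the Kummer class of $\bar x - \bar y$. Thus $\alpha^*\delta(x) = \delta(y + \bar x - \bar y)$.
\end{proof}

\begin{proposition}\label{prop:degree.one}
If $d=1$, then $X_2$ has a divisor of degree $1$ over $F_1$.
\end{proposition}

\begin{proof}
Fix a closed point $\mathfrak{m}$ of $X_2$, and consider the Picard scheme of line bundles on $X_2$ with a trivialization along $\mathfrak{m}$ \cite[Ch.~8--9]{BLR}. Such pairs have no non-trivial automorphisms, so a point of this scheme over any field comes from a line bundle over that field. The degree $0$ component $J$ is an extension of $A = \Jac(X_2)$ by a torus. The degree $1$ component $J^1$ is a $J$-torsor. The generic point of $X_2$ shows that $J^1(F_2) \neq \emptyset$, and we must prove that $J^1(F_1) \neq \emptyset$.

Choose a finite Galois extension $E'/E$ which splits the torus and over which $X_1$ and $J^1$ have points. Its group $\Gamma$ is an $\ell$-group, and $\Gal(F_i'/F_i) = \Gamma$. A point of $J^1(E')$ gives a cocycle $z: \Gamma \to J(E')$. The set $J^1(F_i)$ is non-empty exactly when $z$ is a coboundary in $B_i = J(F_i')$.

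By Hilbert's Theorem 90, the map $H^1(F_1',J) \to H^1(F_1',A)$ is injective. So an element of $H^1(U_1,J[\ell^n])$ is a Kummer class as soon as its image in $H^1(U_1,A[\ell^n])$ is one. By Proposition \ref{prop:kummer}, the map $\alpha^*$ therefore induces homomorphisms
$$B_2/\ell^nB_2 \to B_1/\ell^nB_1.$$
Since $\pi_2 \circ \alpha = \pi_1$, these are $\Gamma$-equivariant and compatible with the maps from $J(E')$. As $z$ is a coboundary in $B_2$, for each $n$ we can write $z = \partial b + \ell^n z'$, where $b \in B_1$ and $z'$ is a $1$-cochain with values in $B_1$.

The $\ell$-power torsion of $B_1$ lies in $J(E')$. It is finite, by Corollary \ref{cor:weights} and because $\chi$ is non-trivial on $P'$; say it is killed by $\ell^a$. From $\ell^n \partial z' = 0$ we conclude that $\ell^a z'$ is a cocycle. Taking $\ell^{n-a} \geq |\Gamma|$ gives
$$[z] = \ell^{n-a}[\ell^a z'] = 0 \quad \mbox{ in } H^1(\Gamma,B_1),$$
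as required.
\end{proof}

\begin{remark*}
For a curve over a number field, Esnault and Wittenberg \cite{EW} obtain a divisor of degree $1$ from an abelian birational section, assuming that the Tate--Shafarevich group of the Jacobian is finite. No such assumption is needed above, because Lemma \ref{le:points} supplies the points $\bar x$ and $\bar y$ which account for the class $e$.
\end{remark*}

We now have everything needed for the main theorem.

\begin{proof}[Proof of Theorem \ref{th:main}]
Isomorphic fields have isomorphic absolute Galois groups, so one implication is clear. For the other, suppose that $S_1 \simeq S_2$. By Theorem \ref{th:constants} we have $d_1=d_2=d$, and we may identify $E_1$ and $E_2$ with a single field $E$.

In case (1), the Lang--Weil estimates give each $X_i$ a smooth point over every sufficiently large finite subfield of $E$. By Lemma \ref{le:projection}, both $F_1$ and $F_2$ are isomorphic to $E(t_1,\ldots,t_d)^{(\ell)}$. We may now assume that the characteristic is $0$.

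In case (3), the pro-$\ell$ group $P$ fixes one of the geometric points lying over the given closed point. So some model of $E(X_1)$ has a smooth $E$-point, and by the Lang--Nishimura lemma $X_1(E) \neq \emptyset$. Lemma \ref{le:points} gives $X_2(E) \neq \emptyset$, and Lemma \ref{le:projection} applies again.

In case (2), the divisor of Proposition \ref{prop:degree.one} is defined over a finite extension of $E(X_1)$ of degree prime to $\ell$. Push it forward to $E(X_1)$ and take its closure in $X_1 \times X_2$. This gives a divisor whose degree over $X_1$ is prime to $\ell$. By symmetry there is also a divisor whose degree over $X_2$ is prime to $\ell$. One of these two, or else their sum, has both degrees prime to $\ell$. Adding $\ell$ times a sufficiently ample divisor makes it very ample and does not change the degrees modulo $\ell$. By Bertini's theorem, it is then linearly equivalent to a smooth geometrically connected curve $Z$. The field $E(Z)$ has degree prime to $\ell$ over both $E(X_1)$ and $E(X_2)$, and so $F_1 \simeq E(Z)^{(\ell)} \simeq F_2$.
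\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
For the fields in both parts, $X$ has a smooth $E$-point. By Lemma \ref{le:projection}, the group $S_\ell(K)$ then depends only on $d$ and the isomorphism class of $k^{(\ell)}$. By Theorem \ref{th:constants}, it determines both. This proves (2). For (1), it remains to observe that if $k$ has $p^f$ elements, then $k^{(\ell)}$ is the fixed field of $f\Z_\ell \subseteq G_{\F_p}$.
\end{proof}

\end{document}
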